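# Murphy's law for codimension one foliations on projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every variety over $\overline{\mathbb Q}$ is stably birational to an irreducible component of the space of codimension one foliations of degree $D$ on $\mathbb P^n$, for all large $D$. In particular, these spaces have components that are not unirational. We also prove that they exhibit every singularity type defined over $\mathbb Q$, and that every number field is the field of definition of a component. The components consist of branched pull-backs of plane foliations with an invariant line arrangement.

## 1. Introduction

The space $\mathrm{Fol}_D(\mathbb P^n)$ of codimension one foliations of degree $D$ is the locally closed subscheme of $\mathbb PH^0(\mathbb P^n,\Omega^1(D+2))$ defined by
$$\omega\wedge d\omega=0,\qquad \operatorname{codim}\operatorname{Sing}\omega\ge2 .$$
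It is defined over $\mathbb Q$. A central problem is to describe its irreducible components for $n\geq 3$.

### Previous results

The components are classified for $D\le1$ by Jouanolou [J] and for $D=2$ by Cerveau and Lins Neto [CL]. For $D=3$, da Costa, Lizarbe and Pereira [CLP] classified the components whose general member has no rational first integral. They also found the first generically non-reduced components.

In arbitrary degree, the known families include:

- the rational and logarithmic components [GL, Ca, CPV];
- components associated with Lie algebra actions [CCGL, CP];
- generic pull-backs from $\mathbb P^2$ [CLE];
- pull-backs from $\mathbb P^2$ branched over one or three invariant lines [CS1, CS2];
- pull-backs of split foliations on ordinary or weighted projective spaces [GMQV, Pe].

The explicit components in these works are unirational and defined over $\mathbb Q$. This leaves open whether all components are so, and which singularities the scheme can have. To my knowledge, no non-unirational component was known, nor any component not defined over $\mathbb Q$. We answer these questions.

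### New results

Call a morphism $U\to X$ a *rational submersion* if it is surjective, its fibres are geometrically irreducible, and $U$ is covered by open subschemes that are $X$-isomorphic to open subschemes of products $X\times\mathbb A^N$. Such morphisms are smooth and are closed under composition.

**Theorem A.** *Let $X$ be an affine scheme of finite type over $\mathbb Q$, and let $n\ge3$. For every sufficiently large $D$ there are an open subscheme $U\subset\mathrm{Fol}_D(\mathbb P^n)$ and a rational submersion $U\to X$, both defined over $\mathbb Q$.*

**Corollary B.** *Fix $n\ge3$.*

1. *Let $X_0$ be an integral variety over $\overline{\mathbb Q}$. For all large $D$, some irreducible component of $\mathrm{Fol}_D(\mathbb P^n)$ is birational to $X_0\times\mathbb P^N$ for some $N$. In particular, for all large $D$ there are components that are neither unirational nor rationally connected.*
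2. *Every singularity of a scheme of finite type over $\mathbb Q$ occurs, up to smooth morphisms, on $\mathrm{Fol}_D(\mathbb P^n)$ for all large $D$. Thus Murphy's law in the sense of Vakil [V] holds over $\mathbb Q$.*
3. *Every number field is the field of definition of a component of $\mathrm{Fol}_D(\mathbb P^n)$ for all large $D$.*

Since $\mathrm{Fol}_D(\mathbb P^n)$ is of finite type over $\mathbb Q$, no other stable birational types, singularity types or fields of definition can occur.

### The construction

Let $M$ be a simple matroid of rank three on $\{1,\dots,r\}$ in which any three of $1,2,3,4$ form a basis. Its realization scheme $\mathcal R_M$ parametrizes tuples $\ell=(\ell_1,\dots,\ell_r)$ of lines in $\mathbb P^2$ such that:

- $\ell_1,\dots,\ell_4$ form the standard frame;
- $\det(\ell_i,\ell_j,\ell_k)$ is invertible if $\{i,j,k\}$ is a basis of $M$, and is zero otherwise.

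We use the same letter for a line and its equation.

Fix pairwise coprime integers $a_1,\dots,a_r\ge2$. Take $\ell\in\mathcal R_M$ and linear forms $x_1,\dots,x_r$ on $\mathbb P^n$ in general position. Take a triple $F$ of forms of degree $\nu$ on $\mathbb P^n$ such that
$$\ell_j(F)=x_j^{a_j}Y_j\qquad(1\le j\le r)$$
for some forms $Y_j$. Finally, let $\Omega$ define a plane foliation of degree $d$ leaving every $\ell_j$ invariant. Put
$$\omega=\frac{F^*\Omega}{\Delta},\qquad \Delta=\prod_j x_j^{a_j-1},\qquad D+2=(d+2)\nu-\sum_j(a_j-1).\tag{1}$$

**Theorem C.** *Let $n\ge 3$. There are integers $d_0=d_0(M)$ and $\nu_0=\nu_0(M,n,a_1,\dots,a_r)$ with the following property. If $d\ge d_0$ and $\nu\ge\nu_0$, then $\mathrm{Fol}_D(\mathbb P^n)$ has an open subscheme $U$, consisting of foliations of the form (1), on which $\omega\mapsto\ell$ is a well-defined rational submersion $U\to\mathcal R_M$ over $\mathbb Q$.*

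For example, by Borisov and Roulleau [BR] there is a matroid on eleven elements whose realization space is birational to the genus one curve $X_1(11)$. So eleven lines already give non-unirational components.

The key idea comes from Costa e Silva [CS1], building on [CLE]. He pulls back a foliation with three invariant lines by a map $(F_0^\alpha:F_1^\beta:F_2^\gamma)$. The base points of the map become stable quasi-homogeneous singularities, which remember the plane foliation. The map is then recovered from the fibres lying in the singular set.

We require the map to branch along only one component of the preimage of each line. This is a linear condition on $F$, and it can be imposed for any arrangement while keeping the base locus in codimension three. At a general base point the map is still monomial. We prove the required stability over Artin rings, and do not use the theorems of [CS1]. The strategy of transporting Mnëv's universality theorem to another moduli space is Vakil's [V].

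## 2. The singularity at a base point

We work over $\mathbb C$ unless otherwise stated. Let $R$ be the Euler field on $\mathbb C^3$, and put $\Lambda=i_R(dX_1\wedge dX_2\wedge dX_3)$. We identify a $3\times3$ matrix with the corresponding linear vector field, and write $\mathcal L$ for the Lie derivative.

For $d\geq2$, let $W$ be the space of forms $\Omega=\sum P_i\,dX_i$ with $\deg P_i=d+1$ and $i_R\Omega=0$. Contraction with $\Lambda$ identifies $H^0(T_{\mathbb P^2}(d-1))$ with $W$. Every element of $W$ is integrable, also with coefficients in a $\mathbb C$-algebra. The line $X_1=0$ is invariant if and only if $X_1$ divides $P_2$ and $P_3$.

A singular point is *nondegenerate* if the eigenvalues $\lambda_1,\lambda_2$ of a local defining vector field are nonzero. If all singular points are nondegenerate, there are $d^2+d+1$ of them, and a line contains at most $d+1$.

A *first-order deformation* of an integrable form $\alpha$ is a 1-form $\eta$ satisfying
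$$\alpha\wedge d\eta+\eta\wedge d\alpha=0.\tag{2}$$
We often use the following division property. Over a polynomial or power series ring, if the coefficients of a 1-form $\alpha$ have no common factor and $\eta$ is a 1-form with $\alpha\wedge\eta=0$, then $\eta$ is a multiple of $\alpha$.

Let $b_1,b_2,b_3$ be pairwise coprime positive integers. Set
$$\varphi(y)=(y_1^{b_1},y_2^{b_2},y_3^{b_3}),\qquad w=b_1b_2b_3,\qquad w_i=w/b_i,\qquad E=\sum w_iy_i\partial_{y_i}.$$
Give $y_i$ and $dy_i$ the weight $w_i$. Let $W^b\subset W$ consist of the forms that leave $X_i=0$ invariant whenever $b_i>1$. For $\Xi\in W^b$ put
$$\Xi^\sharp=\varphi^*\Xi\Big/\prod y_i^{b_i-1}.$$
This is an integrable polynomial form of weight $m=(d-1)w+\sum w_i$, and $i_E\Xi^\sharp=0$.

The next lemma is an infinitesimal form of the stability of quasi-homogeneous singularities [CCGL]. Compare [Pe] for ordinary cones.

**Lemma 1.** *Let $\Omega\in W^b$ have only nondegenerate singular points, each satisfying $\lambda_1/c+\lambda_2/c'\ne0$ for all $c,c'\in\{1,b_1,b_2,b_3\}$. Put $\omega_0=\Omega^\sharp$.*

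*(a) Every polynomial 1-form in $y$ of weight $m$ killed by $i_E$ equals $\Xi^\sharp$ for some $\Xi\in W^b$.*

*(b) On $\mathbb C^3$, the zeros of $\omega_0$ have codimension at least two, and $d\omega_0$ has no zero outside the origin.*

*(c) Let $t=(t_1,\dots,t_{n-3})$ be further variables. Every first-order deformation of $\omega_0$ over $\mathbb C[[y,t]]$ has the form*
$$\eta=\mathcal L_\xi\omega_0+g\omega_0+\Xi^\sharp,$$
*where $\xi$ is a formal vector field, $g$ is a formal function and $\Xi\in W^b$.*

*Proof.* (a) Consider a monomial form $y^e\,dy_i/y_i$ of weight $m$, with $e_i\ge1$. Reducing $\sum e_kw_k=m$ modulo $b_k$ gives $e_k\equiv1\pmod{b_k}$. Hence its product with $\prod y_k^{b_k-1}$ is a constant times $\varphi^*(X^{e'}dX_i/X_i)$. Here $\sum e'_k=d+2$, and $e'_k\ge1$ whenever $k=i$ or $b_k>1$. Since $\varphi_*E=wR$, the claim follows.

(b) Since $i_Ed\omega_0=m\omega_0$, every zero of $d\omega_0$ is a zero of $\omega_0$. Let $y\ne0$ be a zero of $\omega_0$. By symmetry and homogeneity we may assume $y_3=1$.

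Let $\theta$ be the vector field corresponding to $\Omega$ on $X_3=1$. On $y_3=1$, the form $\omega_0$ corresponds, up to a constant, to the lift of $\theta$ by $(y_1^{b_1},y_2^{b_2})$. So $y$ lies over a singular point of $\Omega$. This proves the first assertion.

The eigenvalues of the lift at $y$ are $\lambda_1/c_1$ and $\lambda_2/c_2$, where $c_i=b_i$ if $y_i=0$ and $c_i=1$ otherwise. Their sum is nonzero, so $d\omega_0(y)\ne0$.

(c) Let $J\subset\mathbb C[[y]]$ be the ideal of coefficients of $\omega_0$. The identity $m\omega_0=i_Ed\omega_0$ presents $J$ as the ideal of maximal minors of a $2\times3$ matrix. By (b) and the Hilbert–Burch theorem, $J$ is unmixed of height two. By (b) again, no associated prime of $J$ contains all the coefficients of $d\omega_0$. Therefore
$$h\,d\omega_0\equiv0\pmod J\quad\Longrightarrow\quad h\in J.\tag{3}$$
Expanding in $t$, the same holds over $\mathbb C[[y,t]]$.

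We first remove the variables $t$. Write $\eta=\eta'+\sum h_k\,dt_k$, where $\eta'$ involves only the $dy_i$. The terms of (2) containing two factors $dt$ show that $\sum h_k\,dt_k$ is closed in the $t$ directions. The terms containing one factor give
$$h_k\,d\omega_0+\omega_0\wedge(d_yh_k-\partial_{t_k}\eta')=0.\tag{4}$$
By (3), $h_k\in J\mathbb C[[y,t]]$. Integrating term by term in $t$, we find $H\in J\mathbb C[[y,t]]$ with $\partial_{t_k}H=h_k$ for all $k$. Write $H=i_\xi\omega_0$. After subtracting $\mathcal L_\xi\omega_0=dH+i_\xi d\omega_0$, we may assume that all $h_k$ vanish. Then (4) shows that $\eta-\eta|_{t=0}$ is a multiple of $\omega_0$. So we may assume that $\eta$ involves only $y$.

We can now treat each weight separately. Suppose $\eta$ has weight $k$, and put $h=i_E\eta$. Contracting (2) with $E$ gives
$$h\,d\omega_0=\omega_0\wedge\big((k-m)\eta-dh\big).$$
By (3), $h=i_\xi\omega_0$ for a vector field $\xi$ of weight $k-m$. Contracting $\omega_0\wedge d\omega_0=0$ with $\xi$ gives $h\,d\omega_0=\omega_0\wedge i_\xi d\omega_0$. Hence
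$$\omega_0\wedge\big((k-m)\eta-\mathcal L_\xi\omega_0\big)=0.$$
If $k\neq m$, division gives the required expression for $\eta$.

If $k=m$, then $\xi$ has weight zero and preserves the foliation $\omega_0$. By coprimality, the polynomials of weight $w$ are spanned by the three $y_i^{b_i}$. So $\xi$ is $\varphi$-related to a linear vector field $N$ that preserves the foliation $\Omega$. The field induced by $N$ on $\mathbb P^2$ vanishes at all $d^2+d+1$ singular points. These do not lie in the union of a line and a point, so $N$ is scalar. Thus $\xi\in\mathbb CE$ and $h=0$, and (a) applies. ∎

## 3. The family

### The parameter scheme

This subsection takes place over $\mathbb Q$. Let $\mathcal H\subset(\mathbb P^{n\vee})^r$ be the open set of tuples of hyperplanes $H_j=\{x_j=0\}$ in linearly general position. Put $T=\mathcal R_M\times\mathcal H$.

On $\mathbb P^n_T$, let $\mathcal M\subset\mathcal O^3$ be the sheaf of triples $F$ with $\ell_j(F)\in(x_j^{a_j})$ for all $j$. On $\mathbb P^2_{\mathcal R_M}$, let $\mathcal E$ be the sheaf of relative vector fields tangent to all the $\ell_j$.

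**Lemma 2.** *Both sheaves are flat over their bases, and their formation commutes with arbitrary base change. The sheaf $\mathcal E$ is locally free.*

*Proof.* Near a point lying on exactly the $H_j$ with $j\in I$, choose relative affine coordinates that include these $x_j$. The map
$$\mathcal O^3\to\bigoplus_{j\in I}\mathcal O/(x_j^{a_j})$$
decomposes, monomial by monomial, into the maps $(\ell_j)_{j\in I'}:\mathcal O_T^3\to\mathcal O_T^{I'}$ for subsets $I'\subset I$. By the definition of $\mathcal R_M$, these maps have locally free cokernels. This proves the claims for $\mathcal M$.

Near a point lying on $k\ge1$ of the lines, the equations of $\mathcal R_M$ allow us to write these lines as $u=0$ and $v=c_iu$ for $2\le i\le k$, with the differences of the $c_i$ invertible. Subtracting a multiple of $u\partial_u+v\partial_v$ from a section of $\mathcal E$ leaves a field $g\partial_v$, with $g$ divisible by every $v-c_iu$. So over any base, $\mathcal E$ has the local basis
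$$u\partial_u+v\partial_v,\qquad \prod_{i=2}^k(v-c_iu)\,\partial_v.\tag{5}$$
This proves the claims for $\mathcal E$. ∎

By Serre vanishing and cohomology and base change, we can choose $d_0\ge2r+5$ and $\nu_0>\sum a_j$ so that the following hold for $d\ge d_0$ and $\nu\ge\nu_0$:

- the direct images of $\mathcal M(\nu)$ and $\mathcal E(d-1)$ are vector bundles whose formation commutes with base change;
- $\mathcal M(\nu)$ and $\mathcal E(d-2)$ are globally generated on every fibre.

The integer $d_0$ depends only on $M$. Fix such $d$ and $\nu$.

Let $\mathcal Q\to T$ be the fibre product of the projective bundles of lines in these two vector bundles. It parametrizes the tuples $(\ell,x,F,\Omega)$ of the introduction, with each entry taken up to scale. The projection $\mathcal Q\to\mathcal R_M$ is a rational submersion.

Invariance of $\ell_j$ means that $\Omega=P\,d\ell_j+\ell_j\Omega_1$ for some $P$ and $\Omega_1$. So $x_j^{a_j-1}$ divides $F^*\Omega$ over any base. Each $x_j$ is a nonzerodivisor modulo any power of another $x_k$, so $\Delta$ divides $F^*\Omega$. The quotient is integrable. Thus (1) defines a morphism $\Phi$ to $\mathrm{Fol}_D(\mathbb P^n)$ on the open part of $\mathcal Q$ where the zeros of $\omega$ have codimension at least two.

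### Admissible points

Consider a complex point of $\mathcal Q$. Let $B=\{F=0\}$, and let $f:\mathbb P^n\setminus B\to\mathbb P^2$ be the map given by $F$. Let $Z$ be the set of singular points of $\Omega$ that lie on none of the $\ell_j$.

For $p\in B$ put $I(p)=\{j:p\in H_j\}$. Call $p$ *good* if:

- the $\ell_j$ with $j\in I(p)$ are linearly independent;
- $Y_j(p)\ne0$ for all $j\in I(p)$;
- after completing these $\ell_j$ to a basis by linear forms $\mu_k$, the three functions $x_j$ and $\mu_k(F)$ have independent differentials at $p$.

Local computations take place in an affine chart of $\mathbb P^n$. At a good point, the functions $x_jY_j^{1/a_j}$ and $\mu_k(F)$ form the first three members $y_1,y_2,y_3$ of a coordinate system $(y,t)$. In the target coordinates $(\ell_j,\mu_k)$ we then have
$$F=\varphi(y),\qquad \omega=\text{unit}\cdot\Omega^\sharp(y).\tag{6}$$
The exponents $b_i$ are the $a_j$ for $j\in I(p)$, completed by ones.

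Call $(\ell,x,F,\Omega)$ *admissible* if the following hold.

- **(A1)** The good points are dense in $B$.
- **(A2)** All singular points of $\Omega$ are nondegenerate and satisfy $\lambda_1/c+\lambda_2/c'\ne0$ for all $c,c'\in\{1,a_1,\dots,a_r\}$.
- **(A3)** Every point of $Z$ is a regular value of $f$.

These conditions are constructible.

**Lemma 3.** *The admissible points are dense in every complex fibre of $\mathcal Q\to T$.*

*Proof.* Let $H_I^\circ$ be the set of points lying on exactly the $H_j$ with $j\in I$. It is empty or has codimension $|I|$. Let $\rho$ be the rank of $(\ell_j)_{j\in I}$.

At a point of $H_I^\circ$, the values of the global sections of $\mathcal M(\nu)$ fill the space $\bigcap_{j\in I}\ker\ell_j$. For general $F$ it follows that
$$\dim(B\cap H_I^\circ)\le n-|I|-(3-\rho).$$
This is at most $n-4$ if $I$ is dependent.

If $I$ is independent, then $\mathcal M$ is locally free along $H_I^\circ$, with coordinates $Y_j$ and $\mu_k(F)$. By Bertini's theorem, for general $F$ the $\mu_k(F)$ vanish transversally on $H_I^\circ$. Moreover, the locus where some $Y_j$ with $j\in I$ also vanishes has dimension at most $n-4$. Every component of $B$ has dimension at least $n-3$, so (A1) holds.

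Now fix $F$. Since $\mathcal E(d-2)$ is globally generated, the sections of $\mathcal E(d-1)$ generate its 1-jets at every point. We count the conditions imposed by a failure of (A2) at a given point.

- Off the lines, failure has codimension three.
- On exactly one line, the field is $\alpha u\partial_u+\gamma\partial_v$. It is singular when $\gamma=0$, with eigenvalues $\alpha$ and $\partial_v\gamma$. Failure has codimension two.
- At a double point, the field is $\alpha u\partial_u+\gamma v\partial_v$, with arbitrary eigenvalues. Failure has codimension one.
- At a point on three or more lines, (5) shows that the linear part is an arbitrary scalar matrix. Failure has codimension one.

In each case the codimension exceeds the dimension of the stratum, so a general $\Omega$ satisfies (A2). Finally, the critical values of $f$ lie on a curve, and vanishing at a point off the lines imposes two conditions on $\Omega$. This gives (A3). ∎

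From now until the end of the proof of Proposition 7, fix an admissible point. Choose one good point on each irreducible component of $B$, and call these points *marked*.

By (A1), $B$ has pure codimension three, so $F$ is a regular sequence. For $\tau\in\mathbb P^2$, choose a representative in $\mathbb C^3$, also written $\tau$. Let $V_\tau\subset\mathbb P^n$ be the complete intersection of type $(\nu,\nu)$ defined by $F\equiv0\bmod\mathbb C\tau$. On $V_\tau$ we have $F=s\tau$, where $s$ is a section of $\mathcal O(\nu)$ whose zero scheme is $B$.

For $\tau\in Z$, the scheme $V_\tau$ is smooth off $B$ by (A3). Being a complete intersection of positive dimension, it is therefore reduced, and it is connected. The form $\Delta$ has no zero on $V_\tau\setminus B$, so $\omega$ vanishes on $V_\tau$.

**Lemma 4.**

*(a) Let $\tau\in Z$. A section of $\mathcal O(k)$ on $V_\tau\setminus B$ extends to $V_\tau$ if it is formally regular at every marked point.*

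*(b) The map $f$ is dominant, and its general fibre is irreducible.*

*(c) Every $H_j$ contains a marked point, and $f(H_j\setminus B)$ is dense in $\ell_j$. For $k\ne j$, the form $Y_j$ does not vanish identically on $H_j\cap H_k$.*

*(d) The zeros of $\omega$ have codimension at least two.*

*(e) A homogeneous polynomial of degree less than $(d+5)\nu$ that vanishes to order two along $V_\tau\setminus B$ for all $\tau\in Z$ is zero.*

*Proof.* (a) By faithful flatness of completion, the section is regular near each marked point. So it is regular off a subset of codimension at least two in the Cohen–Macaulay scheme $V_\tau$, and it extends.

(b) Dominance follows from (6). For general $\tau$, the variety $V_\tau$ is smooth off $B$. By (6) and the Chinese remainder theorem, its germ at a good point is the image of a map
$$(z,t)\mapsto(c_1z^{w_1},c_2z^{w_2},c_3z^{w_3},t).$$
This germ is therefore irreducible. A connected Cohen–Macaulay scheme is connected in codimension one [H]. If $V_\tau$ were reducible, two of its components would thus meet along a component of $B$, and hence at a good point. This is a contradiction.

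(c) Given $j\neq k$, choose $l$ such that $\{j,k,l\}$ is a basis of $M$. Then $H_j\cap H_k\cap H_l$ is a component of $B$. At its marked point, $Y_j\ne0$ and (6) holds. All the claims follow.

(d) For general $\tau$, the form $\omega$ has no zero on $V_\tau\setminus B$. A hypersurface of zeros would meet $V_\tau$ inside $B$ in dimension at least $n-3$, so it would contain a component of $B$. This contradicts (6) and Lemma 1(b).

(e) We have $|Z|\ge d^2+d+1-r(d+1)>(d+1)(d-r)$. Suppose $h\neq0$ vanishes as stated. The common zeros of the $P_i(F)$ have codimension two. So a general linear combination of them is coprime to $h$, and it vanishes on every $V_\tau$ with $\tau\in Z$. Bézout's theorem gives
$$(d+1)\nu\deg h\ge2|Z|\nu^2.$$
Hence $\deg h>2(d-r)\nu\ge(d+5)\nu$. ∎

## 4. Two first-order statements

Let $S_k$ be the space of forms of degree $k$ on $\mathbb P^n$. Write $\widehat{\mathcal O}_p$ for the completed local ring of $\mathbb P^n$ at $p$. For a triple of functions $G$, put
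$$\delta(G)=\sum_{i,k}(\partial_kP_i)(F)\,G_k\,dF_i+\sum_iP_i(F)\,dG_i .$$
Thus $(F+\varepsilon G)^*\Omega=F^*\Omega+\varepsilon\delta(G)$ when $\varepsilon^2=0$. For a constant matrix $N$ we have $\delta(NF)=F^*\mathcal L_N\Omega$.

At a singular point $\tau$ of $\Omega$, define the bilinear form
$$\beta_\tau(v,v')=\sum_{i,k}(\partial_kP_i)(\tau)\,v_kv'_i .$$
By Euler's identity and the relation $\sum X_iP_i=0$, it descends to $\mathbb C^3/\mathbb C\tau$. It is the linear part of $\Omega$ at $\tau$, so it is nondegenerate on that quotient.

**Proposition 5.** *Let $\eta\in H^0(\mathbb P^n,\Omega^1((d+2)\nu))$ be a first-order deformation of $F^*\Omega$. Suppose that at every marked point $p$,*
$$\eta=\delta(G_p)+F^*\Xi_p+e_p\omega,\qquad G_p\in\widehat{\mathcal O}_p^{\,3},\quad \Xi_p\in W,\quad e_p\in\widehat{\mathcal O}_p.\tag{7}$$
*Then*
$$\eta=\delta(G)+F^*\Xi+e\omega,\qquad G\in S_\nu^3,\quad \Xi\in W,\quad e\in S_{\deg\Delta},$$
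*where each difference $\Xi-\Xi_p$ has the form $\mathcal L_N\Omega$ for a constant matrix $N$ depending on $p$.*

*Proof.* **Step 1: recovering the map.** As in [GMQV], we restrict (2) to the singular fibres.

Let $\tau\in Z$. Near a point of $V_\tau\setminus B$, choose coordinates $(u,v,t)$, where $u,v$ are the pull-backs of affine coordinates centred at $\tau$. In the corresponding trivialization, $F^*\Omega=i_\theta(du\wedge dv)$ for a vector field $\theta$ in $u,v$. Its divergence at the origin is $\lambda_1+\lambda_2\ne0$.

Along $V_\tau$, equation (2) therefore reads $\eta\wedge du\wedge dv=0$. So there is a unique section $\sigma_\tau$ of $\mathcal O(\nu)\otimes(\mathbb C^3/\mathbb C\tau)$ on $V_\tau\setminus B$ such that
$$\eta=s^d\beta_\tau(\sigma_\tau,dF)\quad\text{at the points of }V_\tau\setminus B.$$

For $\Xi\in W$, define $c_\tau(\Xi)\in\mathbb C^3/\mathbb C\tau$ by $\beta_\tau(c_\tau(\Xi),\cdot)=\Xi(\tau)$. Then (7) gives, formally at $p$,
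$$\sigma_\tau\equiv G_p+s\,c_\tau(\Xi_p)\pmod{\tau}.\tag{8}$$
By Lemma 4(a), $\sigma_\tau$ extends to $V_\tau$.

Choose a basis $\mu_1,\mu_2,\mu_3$ of linear forms on $\mathbb C^3$, with $\mu_i$ vanishing at some $\tau_i\in Z$. The restriction $S_\nu\to H^0(V_{\tau_i},\mathcal O(\nu))$ is surjective, because $V_{\tau_i}$ is a complete intersection of positive dimension. So we can choose $G\in S_\nu^3$ such that $\mu_i(G)$ restricts to $\mu_i(\sigma_{\tau_i})$ for each $i$.

By (8), the entries of $G_p-G$ lie in the ideal $(F_1,F_2,F_3)\widehat{\mathcal O}_p$. Write
$$G_p-G=(N_p+K_p)F,$$
where $N_p$ is a constant matrix and $K_p$ is a formal matrix vanishing at $p$. Put $\Xi'_p=\Xi_p+\mathcal L_{N_p}\Omega$. Then
$$\eta-\delta(G)=\delta(K_pF)+F^*\Xi'_p+e_p\omega.\tag{9}$$

For every $\tau\in Z$, this gives
$$(\sigma_\tau-G)/s\equiv K_p\tau+c_\tau(\Xi'_p)\pmod\tau$$
formally at $p$. By Lemma 4(a), the left side is regular on $V_\tau$, and hence constant. Evaluation at $p$ shows that the constant is $c_\tau(\Xi'_p)$.

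Fix a marked point $p_0$, and put
$$\Xi=\Xi'_{p_0},\qquad \eta_1=\eta-\delta(G)-F^*\Xi.$$
Then $\eta_1$ is a first-order deformation of $F^*\Omega$ that vanishes at every point of $V_\tau\setminus B$, for all $\tau\in Z$.

**Step 2: $\eta_1$ kills the tangent spaces of the fibres.** In the coordinates above, write $\eta_1=\eta'+\sum h_k\,dt_k$, with $\eta'$ a combination of $du$ and $dv$. All its coefficients lie in the ideal $(u,v)$. The coefficient of $du\wedge dv\wedge dt_k$ in (2), computed as in (4), gives
$$\theta(h_k)-(\operatorname{div}\theta)h_k\in(u,v)^2.$$
The linear part of $\theta$ acts on linear forms in $u,v$ with eigenvalues $\lambda_1$ and $\lambda_2$. Neither equals $\lambda_1+\lambda_2$. Hence $h_k\in(u,v)^2$.

Locally $F^*\Lambda$ is a multiple of $du\wedge dv$. So the polynomial form $\eta_1\wedge F^*\Lambda$ vanishes to order two along each $V_\tau\setminus B$. Its coefficients have degree $(d+5)\nu-3$. By Lemma 4(e),
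$$\eta_1\wedge F^*\Lambda=0.$$

**Step 3: descent.** Take coordinates $(u,v,t)$ of the same kind at a general point of $\mathbb P^n$. By Step 2, $\eta_1$ has no $dt$ terms. Equation (2) then gives $\partial_{t_k}(\eta_1\wedge F^*\Omega)=0$. By Lemma 4(b), it follows that
$$\eta_1\wedge F^*\Omega=F^*(g\Lambda)$$
for a homogeneous rational function $g$ on $\mathbb C^3$ of degree $2d+1$.

At a marked point $p$, equation (9) now gives
$$F^*\big(g\Lambda-(\Xi'_p-\Xi)\wedge\Omega\big)=\delta(K_pF)\wedge F^*\Omega.$$
Use the coordinates (6), giving $y_i$ the weight $w_i$ and each $t_k$ the weight one. The left side is a weighted homogeneous rational form of weight $2(d+2)w$. Every term on the right has greater weight, since $K_p(p)=0$. Clearing the homogeneous denominator, we see that both sides vanish. Thus
$$g\Lambda=(\Xi'_p-\Xi)\wedge\Omega\quad\text{for every marked }p.$$

Taking $p=p_0$ gives $g=0$. So $\eta_1=e\omega$, by Lemma 4(d) and division. For every other marked $p$ we obtain $\Xi'_p-\Xi\in\mathbb C\Omega=\mathbb C\,\mathcal L_R\Omega$. This proves the last assertion. ∎

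The next lemma will show that the branching persists under deformation.

**Lemma 6.** *Let $G\in S_\nu^3$, and suppose that $\delta(G)\equiv e\omega\pmod\Delta$ for a polynomial $e$. Then there are linear forms $\dot x_j$ such that*
$$\ell_j(G)\equiv a_jx_j^{a_j-1}\dot x_jY_j\pmod{x_j^{a_j}}\qquad(1\le j\le r).$$

*Proof.* Fix $j$, and write $x,a,Y$ for $x_j,a_j,Y_j$. Choose a good point on $H_j$, and use the coordinates (6) with $\ell_j=X_1$ and $b_1=a$. Then $X_1$ divides $P_2$ and $P_3$, but not $P_1$.

We first show that $x^{a-1}$ divides $G_1$. Put $\omega_0=\Omega^\sharp$. Decompose the germ of $G$ as $\sum G^{(k)}$ by weight, now giving the $t$ variables weight zero. By hypothesis and homogeneity,
$$\delta(G^{(k)})\wedge\omega_0\equiv0\pmod{y_1^{a-1}}.\tag{10}$$
Contracting with $E$ shows that $y_1^{a-1}$ divides $i_E\delta(G^{(k)})$. Using $\sum_iX_i\partial_lP_i=-P_l$, we compute
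$$i_E\delta(G^{(k)})=(k-w)\sum_iP_i(F)G_i^{(k)}.$$
So $y_1^{a-1}$ divides $G_1^{(k)}$ whenever $k\ne w$.

In weight $w$ we have $G^{(w)}=\sum_\kappa t^\kappa N_\kappa F$, with constant matrices $N_\kappa$. Modulo $y_1$, the form $\omega_0$ is a nonzero multiple of $dy_1$. The terms of (10) without $dt$ therefore show that each $\mathcal L_{N_\kappa}\Omega$ leaves $\ell_j$ invariant.

Let $\tau\in\ell_j$ be a singular point of $\Omega$. Then $(\mathcal L_{N_\kappa}\Omega)(\tau)=\beta_\tau(N_\kappa\tau,\cdot)$ vanishes on $\ker\ell_j$. By invariance of $\ell_j$, the form $\beta_\tau$ also vanishes on $\ker\ell_j\times\ker\ell_j$. Nondegeneracy forces $N_\kappa\tau\in\ker\ell_j$. There are at least two such points $\tau$, namely the intersections of $\ell_j$ with the other lines. So $N_\kappa$ preserves $\ker\ell_j$, and $y_1^a$ divides $G_1^{(w)}$.

We conclude that $G_1=x^{a-1}g$ for a polynomial $g$. Put $\Delta_j=\Delta/x^{a-1}$. Direct substitution gives
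$$\delta(G)\equiv(a-1)x^{a-2}gP_1(F)\,dx\pmod{x^{a-1}},$$
$$\Delta_j\omega\equiv aYP_1(F)\,dx\pmod x.$$
Since $x$ does not divide $\omega$, the hypothesis implies
$$aYe\equiv(a-1)x^{a-2}g\Delta_j\pmod{x^{a-1}}.$$

By Lemma 4(c), $Y$ is nonzero modulo $x$ and coprime to $\Delta_j$ modulo $x$. Thus $x^{a-2}$ divides $e$, and $Y$ divides $g$ modulo $x$. Since $\deg g=\deg Y+1$, the lemma follows. ∎

## 5. Proof of Theorem C

**Proposition 7.** *The morphism $\Phi$ is smooth at every admissible point.*

*Proof.* By Lemma 4(d), $\Phi$ is defined there. We verify the infinitesimal lifting criterion.

Let $A$ be an Artin local $\mathbb C$-algebra with residue field $\mathbb C$. Let $0\neq\varepsilon\in\mathfrak m_A$ satisfy $\mathfrak m_A\varepsilon=0$, and put $A'=A/(\varepsilon)$. Suppose we are given:

- a point $(\ell',x',F',\Omega')\in\mathcal Q(A')$ lifting the admissible point;
- an integrable form $\omega_A\in H^0(\Omega^1(D+2))\otimes A$ lifting $\omega'=F'^*\Omega'/\Delta'$.

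We must lift the tuple to a point of $\mathcal Q(A)$ with image $[\omega_A]$.

**Step 1: local lifts.** Let $p$ be a marked point. Complete the $\ell'_j$, $j\in I(p)$, to a basis of linear forms, giving a matrix $L'\in\mathrm{GL}_3(A')$. Extracting roots of units as in (6), we obtain
$$L'F'=\varphi(y'),\qquad \Omega'=L'^*\Psi',\qquad \omega'=u'\,\Psi'^\sharp(y').$$
Here $\Psi'\in W^b\otimes A'$, the entries of $y'$ lie in $\widehat{\mathcal O}_p\otimes A'$, and $u'$ is a unit of that ring.

Choose arbitrary lifts $L_A,y_A,\Psi_A,u_A$, with $\Psi_A\in W^b\otimes A$. The forms $u_A^{-1}\omega_A$ and $\Psi_A^\sharp(y_A)$ are both integrable and agree modulo $\varepsilon$. So their difference is $\varepsilon$ times a first-order deformation of their common reduction. By Lemma 1(c), we can change $y_A$, $u_A$ and $\Psi_A$ by multiples of $\varepsilon$ so that
$$\omega_A=u_A\Psi_A^\sharp(y_A).$$

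Put $F_p=L_A^{-1}\varphi(y_A)$ and $\Omega_p=L_A^*\Psi_A$. These lift $F'$ and $\Omega'$, and
$$F_p^*\Omega_p=\Delta_p\,\omega_A\tag{11}$$
for some $\Delta_p\in\widehat{\mathcal O}_p\otimes A$ lifting $\Delta'$. Moreover, $\Omega_p$ leaves invariant a lift of $\ell'_j$ for each $j\in I(p)$.

**Step 2: a global lift.** Choose arbitrary homogeneous lifts $\tilde F,\tilde\Omega,\tilde\Delta$ of $F',\Omega',\Delta'$, with $\tilde\Omega\in W\otimes A$. Write
$$\tilde\Delta\omega_A-\tilde F^*\tilde\Omega=\varepsilon\eta.$$
Both terms on the left are integrable, so $\eta$ is a first-order deformation of $F^*\Omega$. By (11), it satisfies (7) with
$$F_p=\tilde F+\varepsilon G_p,\qquad \Omega_p=\tilde\Omega+\varepsilon\Xi_p,\qquad \Delta_p=\tilde\Delta-\varepsilon e_p.$$

Take $G,\Xi,e$ from Proposition 5. Put $F_A=\tilde F+\varepsilon G$, $\Omega_A=\tilde\Omega+\varepsilon\Xi$ and $\Delta_A=\tilde\Delta-\varepsilon e$. Then
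$$F_A^*\Omega_A=\Delta_A\omega_A.\tag{12}$$
For each marked $p$, we also have $\Omega_A=(1+\varepsilon N)^*\Omega_p$ for some matrix $N$. Every $H_j$ contains a marked point. Hence $\Omega_A$ leaves invariant a lift $\ell_{j,A}$ of every $\ell'_j$.

**Step 3: the incidences persist.** Suppose that $\ell_i,\ell_j,\ell_k$ meet at a point $q$. This is a nondegenerate singular point of $\Omega$. So it lifts to a unique zero $q_A\in\mathbb P^2(A)$ of $\Omega_A$.

A local vector field defining $\Omega_A$ restricts to a vector field on $\ell_{j,A}$, whose reduction has a simple zero at $q$. By Hensel's lemma, this zero lifts to an $A$-point of $\ell_{j,A}$. By uniqueness, that point is $q_A$. The same holds for $i$ and $k$. Therefore
$$\det(\ell_{i,A},\ell_{j,A},\ell_{k,A})=0\quad\text{in }A.$$
After a change of target coordinates congruent to the identity modulo $\varepsilon$, the first four lines are standard. Thus $\ell_A\in\mathcal R_M(A)$.

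**Step 4: the branching persists.** Lift $x'$ to $\hat x$. The direct image of $\mathcal M(\nu)$ is a vector bundle, so we can lift $F'$ to some $\hat F$ with $(\ell_A,\hat x,\hat F,\Omega_A)\in\mathcal Q(A)$. Write $\hat F^*\Omega_A=\hat\Delta\hat\omega$ as in (1), and put
$$F_A=\hat F+\varepsilon \dot F,\qquad \Delta_A=\hat\Delta+\varepsilon \dot\Delta,\qquad \omega_A=\hat\omega+\varepsilon\dot\omega.$$
Equation (12) gives $\delta(\dot F)=\dot\Delta\,\omega+\Delta\dot\omega$.

Apply Lemma 6, and set $x_{j,A}=\hat x_j+\varepsilon\dot x_j$. Then $x_{j,A}^{a_j}$ divides $\ell_{j,A}(F_A)$. So $(\ell_A,x_A,F_A,\Omega_A)$ is a point of $\mathcal Q(A)$ lifting the given point.

Its image under (1) is $\omega_A+\varepsilon\zeta$ for some $\zeta$, and (12) implies $\zeta\wedge\omega=0$. By Lemma 4(d), $\zeta\in\mathbb C\omega$. So the image is $[\omega_A]$, as required. ∎

**Lemma 8.** *The morphism $\Phi$ is injective on admissible points.*

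*Proof.* Let $(\ell,x,F,\Omega)$ and $(\ell',x',F',\Omega')$ be admissible points giving the same $\omega$.

At a general point of $\mathbb C^{n+1}$, the kernel of $dF'$ is spanned by polynomial vector fields $\xi$ that annihilate $F'$ and whose coefficients are, up to sign, $3\times3$ minors of $dF'$. For such a field, $i_\xi\omega=0$. Contracting $\omega\wedge F^*\Lambda=0$ with $\xi$ gives
$$\omega\wedge i_\xi F^*\Lambda=0.$$
The coefficients of $i_\xi F^*\Lambda$ have degree $6\nu-5$. This is less than $D+1$, the degree of the coefficients of $\omega$. By division, $i_\xi F^*\Lambda=0$.

By Lemma 4(b), it follows that $f=\psi\circ f'$ for a dominant rational self-map $\psi$ of $\mathbb P^2$. Write $\psi$ using coprime forms. The common zeros of $\psi(F')$ have codimension at least two, since $F'$ is a regular sequence. So $F$ is a constant multiple of $\psi(F')$, and $\psi$ is linear.

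Hence $\psi^*\Omega$ is proportional to $\Omega'$, and $\Delta$ is proportional to $\Delta'$. The exponents $a_j-1$ are positive and distinct, so $H_j=H_j'$ for all $j$. By Lemma 4(c), $\psi$ maps $\ell'_j$ to $\ell_j$. It therefore fixes the standard frame, and is the identity. ∎

*Proof of Theorem C.* Let $U\subset\mathcal Q$ be the open subscheme on which $\Phi$ is defined and smooth. It is defined over $\mathbb Q$. By Lemma 3 and Proposition 7, it surjects onto $\mathcal R_M$. So $U\to\mathcal R_M$ is a rational submersion.

It remains to show that $\Phi|_U$ is an open immersion, which we may check over $\mathbb C$. The admissible set is constructible and dense, so it contains a dense open subset $U_0\subset U$. By Lemma 8, the smooth morphism $\Phi|_U$ is injective on $U_0$. It is therefore étale.

Both projections $U\times_{\mathrm{Fol}}U\to U$ are then étale, so the pairs with both entries in $U_0$ are dense. These pairs lie on the diagonal, which is an open and closed subscheme. Thus the diagonal is the whole fibre product. So $\Phi|_U$ is an étale monomorphism, that is, an open immersion. ∎

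## 6. Proofs of Theorem A and Corollary B

We use the scheme-theoretic form of Mnëv's theorem [Mn], due to Lafforgue [La, Théorème I.14]. See also [Car, Theorem 5.3].

> *For every affine scheme $X$ of finite type over $\mathbb Z$, there is a matroid of rank three such that $\mathrm{PGL}_3$ acts freely on its scheme of realizations in $\mathbb P^2$, and the quotient is isomorphic to an open subscheme of some $X\times\mathbb A^N$ that surjects onto $X$.*

*Proof of Theorem A.* We may assume that $X$ is nonempty. Apply the quoted theorem to an integral model of $X$, and extend scalars to $\mathbb Q$. Deleting repeated elements, we may take the matroid $M$ to be simple.

A realization of $M$ contains four points in general position. Otherwise it would lie in the union of a line and a point, and would have a nontrivial stabilizer. Normalizing these four points and passing to the dual plane identifies the quotient with $\mathcal R_M$. So we have a rational submersion $\mathcal R_M\to X$. We compose it with the one given by Theorem C.

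It remains to obtain every large degree. Fix $d\ge d_0(M)$ such that $q=d+2$ is an odd prime. By Dirichlet's theorem, for each residue class modulo $q$ there are distinct primes $a_1,\dots,a_r$ with $\sum(a_j-1)$ in that class. Fix one such tuple for each class. As $\nu$ ranges over the integers $\nu\ge\nu_0$ for these finitely many tuples, the numbers
$$D=q\nu-\sum(a_j-1)-2$$
cover all sufficiently large integers. ∎

*Proof of Corollary B.* A rational submersion $U\to X$ is universally open and has geometrically irreducible fibres. It therefore induces a Galois-equivariant bijection between the geometric irreducible components of $U$ and those of $X$. With reduced structures, the component lying over $X_i$ is birational to $X_i\times\mathbb P^N$ for some $N$. The closures of the components of $U$ are components of $\mathrm{Fol}_D(\mathbb P^n)$.

For (1), descend an affine open subset of $X_0$ to a number field, and regard it as a $\mathbb Q$-scheme $X$. Taking $X_0$ to be an elliptic curve gives the last assertion of (1).

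Statement (2) holds because $U\to X$ is smooth and surjective.

For (3), take $X=\operatorname{Spec}K$, where $K$ is the given number field. ∎

## References

[BR] L. Borisov, X. Roulleau, *Modular curves $X_1(n)$ as moduli spaces of point arrangements and applications*, arXiv:2404.04364.

[Ca] O. Calvo-Andrade, *Irreducible components of the space of holomorphic foliations*, Math. Ann. 299 (1994).

[Car] D. Cartwright, *Lifting matroid divisors on tropical curves*, Res. Math. Sci. 2 (2015); arXiv:1502.03759.

[CCGL] O. Calvo-Andrade, D. Cerveau, L. Giraldo, A. Lins Neto, *Irreducible components of the space of foliations associated to the affine Lie algebra*, Ergodic Theory Dynam. Systems 24 (2004).

[CL] D. Cerveau, A. Lins Neto, *Irreducible components of the space of holomorphic foliations of degree two in $\mathbb{CP}(n)$, $n\ge3$*, Ann. of Math. 143 (1996).

[CLE] D. Cerveau, A. Lins Neto, S. J. Edixhoven, *Pull-back components of the space of holomorphic foliations on $\mathbb{CP}(n)$, $n\ge3$*, J. Algebraic Geom. 10 (2001).

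[CLP] R. C. da Costa, R. Lizarbe, J. V. Pereira, *Codimension one foliations of degree three on projective spaces*, arXiv:2102.10608.

[CP] F. Cukierman, J. V. Pereira, *Stability of holomorphic foliations with split tangent sheaf*, Amer. J. Math. 130 (2008).

[CPV] F. Cukierman, J. V. Pereira, I. Vainsencher, *Stability of foliations induced by rational maps*, Ann. Fac. Sci. Toulouse Math. 18 (2009).

[CS1] W. Costa e Silva, *Branched pull-back components of the space of codimension 1 foliations on $\mathbb P^n$*, arXiv:1503.07827.

[CS2] W. Costa e Silva, *Stability of branched pull-back projective foliations*, arXiv:1503.07923.

[GL] X. Gómez-Mont, A. Lins Neto, *Structural stability of singular holomorphic foliations having a meromorphic first integral*, Topology 30 (1991).

[GMQV] J. Gargiulo Acea, A. Molinuevo, F. Quallbrunn, S. Velazquez, *Stability of pullbacks of foliations on weighted projective spaces*, arXiv:2212.12974.

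[H] R. Hartshorne, *Complete intersections and connectedness*, Amer. J. Math. 84 (1962).

[J] J.-P. Jouanolou, *Équations de Pfaff algébriques*, Lecture Notes in Math. 708, Springer, 1979.

[La] L. Lafforgue, *Chirurgie des grassmanniennes*, CRM Monograph Series 19, AMS, 2003.

[Mn] N. E. Mnëv, *The universality theorems on the classification problem of configuration varieties and convex polytopes varieties*, in Lecture Notes in Math. 1346, Springer, 1988.

[Pe] P. Perrella, *Deformations of pullback foliations*, arXiv:2412.19968.

[V] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).
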